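# The Artin–Tate pairing of a regular arithmetic scheme is alternating

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tate conjectured that the Artin–Tate pairing on the Brauer group of a smooth proper surface over a finite field is symplectic. This, and its analogue for higher Brauer groups, was proved by Feng in odd characteristic and by Carmeli and Feng in characteristic 2. We prove that the pairing is alternating for every regular scheme of even dimension that is proper and flat over $\mathbb Z$. Nothing is assumed about the fibres, the real points, or projectivity. It follows that the pairing is symplectic for all regular proper arithmetic surfaces, and in every even dimension at the primes of semistable reduction.

## 1. Introduction

### 1.1. The pairing

Let $X$ be a connected regular scheme of dimension $2d\ge 2$, proper over $\mathbb Z$. For $m=p^r$, let $\mathbb Z/m(n)$ be the syntomic complex of [BL]. It is $\mu_m^{\otimes n}$ on $X[1/p]$, and $\mathbb Z/m(1)$ computes the flat cohomology of $\mu_m$.

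Put $G=\mathrm{Gal}(\mathbb C/\mathbb R)$. Let $H_c$ be étale cohomology relative to the real locus, so that there is an exact sequence
$$\cdots\to H^a_c(X,-)\xrightarrow{\ x\mapsto\bar x\ } H^a(X,-)\to H^a_G(X(\mathbb R),-)\to\cdots .$$
If $X(\mathbb R)=\emptyset$, then $H_c=H$. Define
$$S_p(X)=\operatorname{im}\big(H^{2d}_c(X,\mathbb Q_p/\mathbb Z_p(d))\to H^{2d}(X,\mathbb Q_p/\mathbb Z_p(d))\big),$$
and let $\mathrm{Br}^d(X)_p$ be the quotient of $S_p(X)$ by its maximal divisible subgroup.

Over a finite field, this is the $p$-part of the group $\mathrm{Br}^d(X)_{\rm nd}$ of [CF]. For $d=1$, it is the non-divisible quotient of $\mathrm{Br}_0(X)[p^\infty]$, where $\mathrm{Br}_0(X)$ is the group of Brauer classes vanishing at all real points (see §7).

There is a trace isomorphism $\mathrm{tr}\colon H_c^{4d+1}(X,\mathbb Q_p/\mathbb Z_p(2d))\to\mathbb Q_p/\mathbb Z_p$; for flat $X$ we construct it in Proposition 5.3. Let $\delta$ be the Bockstein with values in $\varprojlim_r H^{2d+1}(X,\mathbb Z/p^r(d))$. The *Artin–Tate pairing* is
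$$\langle x,y\rangle=\mathrm{tr}(x\cup\delta\bar y),\qquad x,y\in H_c^{2d}(X,\mathbb Q_p/\mathbb Z_p(d)).$$
It is skew-symmetric by the Leibniz rule. So it depends only on $\bar x$ and $\bar y$, and it descends to $\mathrm{Br}^d(X)_p$. Whether it is alternating is a question only for $p=2$.

### 1.2. Known results

*Over finite fields.* Tate's conjecture [Ta] that the pairing is symplectic was proved, in all even dimensions, by Feng [Fe] in odd characteristic and by Carmeli–Feng [CF] in characteristic 2.

*For $X$ flat over $\mathbb Z$.* The following results were known.

- Saito [Sai] proved that the Brauer group of an arithmetic surface is self-dual; see also Flach–Siebel [FS].
- Sato [Sat] proved the duality theorem in all dimensions when $X$ is semistable at $p$. For surfaces he obtains alternation for $p\geq3$, but only skew-symmetry for $p=2$.
- For a surface with *finite* Brauer group, the order of $\mathrm{Br}_0(X)$ is a square. This follows from the order formulas of Geisser [Ge2] and Flach–Siebel together with the theorem of Poonen–Stoll [PS]. It does not determine whether the pairing is alternating.
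- Carmeli–Shusterman–Zehavi [CSZ] proved Wu formulas over rings of $S$-integers with 2 inverted. The pairing above involves the fibres at 2.

### 1.3. New results

**Theorem A.** *Let $X$ be a connected regular scheme of dimension $2d$, proper and flat over $\mathbb Z$. For every prime $p$, including $p=2$, the Artin–Tate pairing on $\mathrm{Br}^d(X)_p$ is alternating.*

**Theorem B.** *Suppose in addition that either $d=1$, or $X$ is smooth or semistable over a number ring near its fibres of characteristic $p$. Then $\mathrm{Br}^d(X)_p$ is finite and the pairing is symplectic. In particular the group has the form $A\times A$, and its order is a square.*

A connected regular proper $\mathbb Z$-scheme is either flat over $\mathbb Z$ or smooth over a finite field. So, combined with [Fe, CF], Theorem A gives alternation for **every** regular proper $\mathbb Z$-scheme of even dimension. Theorem B gives Tate's symplecticity statement for **every** such scheme of dimension two, without assuming that the Brauer group is finite. To my knowledge, the case $p=2$ of both theorems is new already for $d=1$.

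For $d\geq2$ we do not prove non-degeneracy at primes where $X$ is not semistable. It would follow from the corresponding duality theorem.

### 1.4. Method

As in [Fe, CF], we relate $\langle x,x\rangle$ to a stable cohomology operation and apply a Riemann–Roch formula. Unlike those papers, we never identify the operation or compute a Wu class. We show only that $u\mapsto\frac1m u\cup\beta u$ extends to *some* $\mathbb P^1$-stable operation over $\mathbb Z$ (§4). We then push forward to $\mathbb P^N_{\mathbb Z}$ (§5), where *all* stable operations of the relevant degrees vanish (§6).

Stability comes from a weak Freudenthal theorem valid in all characteristics (§3). Asok–Bachmann–Hopkins [ABH] proved a stronger theorem in characteristic zero. Our proof applies Whitney's double point count to a smooth model of framed correspondences, in the spirit of [EHKSY, Dr]. Bachmann and Hopkins [BHop] recently determined the motivic Steenrod algebra over any base. We use neither their theorem nor the theorems of [Fe, CF].

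From now on, $X$ is flat over $\mathbb Z$.

## 2. Preliminaries

### 2.1. Notation

Write $\mathrm{SH}(S)$ for the stable motivic $\infty$-category and put $T=S^{2,1}$. Let $\Sigma^\infty\dashv\Omega^\infty$ be the adjunction with pointed motivic spaces. Put
$$F(E)=\operatorname{fib}(\Sigma^\infty\Omega^\infty E\to E).$$
A spectrum is *$c$-effective* if it lies in the localizing subcategory generated by the $T^c\wedge U_+$ with $U$ smooth. It then has no motivic cohomology in weights $<c$. Étale sheaves are taken to be hypercomplete.

### 2.2. Quoted results

Let $m=p^r$, and let $n\ge0$ unless stated otherwise. Write $j$ for the inclusion of the locus where $p$ is invertible.

**(Q1)** On a regular scheme flat over $\mathbb Z$, the complex $\mathbb Z/m(n)$ lies in degrees $[0,n]$. Its map to $Rj_*\mu_m^{\otimes n}$ is an isomorphism on $\mathcal H^a$ for $a<n$. On $\mathcal H^n$ it is injective, with image generated by symbols of units. In the semistable case, $\mathbb Z/m(n)$ is Sato's complex [BM, Theorem 1.8 and §1].

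**(Q2)** The functor $R\mapsto R\Gamma(R,\mathbb Z/m(n))$ is left Kan extended from smooth $\mathbb Z$-algebras [BL, 8.4.10]. The projective bundle formula holds [BL, 9.1.1], with $\mathbb Z/m(n)=j_!\mu_m^{\otimes n}$ for $n<0$. For henselian local $R$, the truncation $\tau^{>n}R\Gamma(R,\mathbb Z/m(n))$ depends only on the residue field, and it vanishes if that field is separably closed. In residue characteristic $p$ this is [AMMN, Theorems 5.1, 5.2]; otherwise it is standard.

**(Q3)** The oriented commutative ring spectrum $H\mathbb Z\in\mathrm{SH}(\mathbb Z)$ pulls back to Voevodsky's spectrum over each field [Sp]. On smooth schemes $Y$ over $\mathbb Z$ or a field, motivic cohomology of weight $n$ modulo $m$ is
$$M(n)=L_{\rm Nis}\,\tau^{\le n}R\Gamma(-,\mathbb Z/m(n)).$$
This identification respects products, first Chern classes and change of $m$. It is the Beilinson–Lichtenbaum theorem; see [Ge1, Sp], and [BEM] for this coherent form. Weight zero cohomology is $\Lambda^{\pi_0Y}$, placed in degree 0. For closed $Q\subset Y$, localization gives $H_Q^{a,n}(Y;\Lambda)=0$ for $a>2n$.

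**(Q4)** Let $Y$ be connected, regular, proper and flat over $\mathbb Z$, of dimension $n$. Let $\widehat H_c$ be the usual compactly supported cohomology, defined using the Tate cohomology $\widehat H_G(Y(\mathbb C))=\widehat H_G(Y(\mathbb R))$ at infinity. Since $\dim Y(\mathbb R)\le n-1$, the map $H^a_G(Y(\mathbb R))\to\widehat H^a_G(Y(\mathbb R))$ is onto for $a\ge n-1$ and bijective for $a\geq n$. Hence $H^a_c(Y)\to\widehat H^a_c(Y)$ is onto for $a\ge n$ and bijective for $a>n$.

Artin–Verdier duality and purity give $\widehat H_c^{2n+1}(Y[1/p],\mu_m^{\otimes n})=\mathbb Z/m$. For each closed point $y\in Y[1/p]$, the group $H^{2n+1}_y(Y,\mu_m^{\otimes n})$ maps isomorphically onto it. See [Mi, Chapter II] and [Sat, §1.2].

### 2.3. Étale realization

For $E\in\mathrm{SH}(\mathbb Z)$ and a ring $R$, let $E(R)$ be the spectrum of maps from the unit to $E_R$ in $\mathrm{SH}(R)$. Let $\mathrm{Lan}\,E$ be the left Kan extension of $E(-)$ from smooth $\mathbb Z$-algebras to all rings, and let $E^{\text{ét}}$ be its étale sheafification. The maps
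$$E^{\text{ét}}\longleftarrow\mathrm{Lan}\,E\longrightarrow E(-)\tag{2.1}$$
are natural for all maps of motivic spectra, whether or not they are $H\mathbb Z$-linear. The following argument is standard; compare [BEM].

**Lemma 2.1.**

(a) *For $E=\Sigma^{a,n}H\mathbb Z/m$, one has $E^{\text{ét}}=\mathbb Z/m(n)[a]$. If $a\ge n$, its underlying sheaf of spaces is the sheafified left Kan extension of $\Omega^\infty E$.*

(b) *For $E=\Sigma^{2n,n}H\mathbb Z/m$ and every point $s$ of $\operatorname{Spec}\mathbb Z$, one has $s^*F(E)\simeq F(s^*E)$.*

*Proof.* Let $R$ be henselian local. Choose a simplicial resolution $R_\bullet\to R$ by ind-smooth henselian local $\mathbb Z$-algebras, with surjective matching maps. One builds it inductively by henselizing polynomial algebras. Maps from a smooth algebra $A$ lift along surjections of henselian local rings, so $|\mathrm{Hom}(A,R_\bullet)|\simeq\mathrm{Hom}(A,R)$. Thus the value at $R$ of any left Kan extension is the realization of its values on $R_\bullet$.

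Apply this to the fibre sequence $M(n)\to R\Gamma(-,\mathbb Z/m(n))\to\tau^{>n}R\Gamma(-,\mathbb Z/m(n))$. By (Q2), the middle term is Kan extended and the last term is constant on $R_\bullet\to R$. Hence $|M(n)(R_\bullet)|\simeq M(n)(R)$. For $a\geq n$, the same holds for the underlying spaces of the connective spectra $M(n)[a]$. Taking $R$ strictly henselian gives (a).

The spectrum $H\mathbb Z/m$ is the $\Omega$-spectrum whose spaces underlie the $M(n)[2n]$, with bonding maps given by $c_1(\mathcal O_{\mathbb P^1}(1))$. Presheaf pullback along $s$ is left Kan extension. So the levelwise pullback is, Nisnevich locally, the corresponding $\Omega$-spectrum over $k(s)$. Therefore $s^*\Omega^\infty E\simeq\Omega^\infty s^*E$, which gives (b). ∎

Passing to the colimit extends (a) to coefficients in $\mathbb Q_p/\mathbb Z_p$.

## 3. A Freudenthal theorem over perfect fields

Let $k$ be a perfect field and $d\ge1$. Put $\mathcal C_d=T^d\wedge\mathrm{SH}^{\rm veff}(k)$. By the recognition principle [EHKSY, 3.5.14, 3.5.15], $\mathcal C_d$ is generated under sifted colimits by the suspension spectra of the spaces $A=T^d\wedge U_+$, and $\Omega^\infty$ preserves sifted colimits on $\mathcal C_d$. So $F$ does too.

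We may take $U$ affine and equipped with an étale map $e\colon U\to\mathbb A^s$. Indeed, such $U$ generate by Zariski descent, and they are closed under finite disjoint unions after multiplying by affine spaces.

Say that a spectrum $Y$ has *property $(*)$* if it is $2d$-effective and $H^{a,2d}(Y;\Lambda)=0$ for all $a<4d$ and all $\Lambda$. This property is preserved by colimits and extensions. It holds for $(2d+1)$-effective spectra, and for Thom spectra of vector bundles of rank $\geq2d$.

**Theorem 3.1.** *For every $E\in\mathcal C_d$, the spectrum $F(E)$ is $2d$-effective. If $k$ is infinite, it has property $(*)$.*

*Proof.* Assume first that $k$ is infinite. It suffices to treat $E=\Sigma^\infty A$.

Garkusha and Panin [GP, Theorem 4.1] (with [DP] in characteristic 2) identify the unit $A\to\Omega^\infty\Sigma^\infty A$, up to motivic equivalence, with $A\to\operatorname{colim}_n\mathrm{Fr}_n$. Here $\mathrm{Fr}_n$ is the presheaf of framed correspondences of level $n$ with target $A$. Because $e$ is étale, an element of $\mathrm{Fr}_n(Y)$, for $Y$ smooth affine, consists of:

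- a closed subscheme $Z\subset\mathbb A^n_Y$, finite over $Y$, and a map $g\colon Z\to U$;
- functions $\varphi=(\varphi_1,\dots,\varphi_{d+n})$ and $\gamma=(\gamma_1,\dots,\gamma_s)$ on the henselization of $\mathbb A^n_Y$ along $Z$, such that $\varphi$ generates the ideal of $Z$ and $\gamma|_Z=e\circ g$.

The map $A\to\mathrm{Fr}_n$ sends $(a,u)\in\mathbb A^d\times U$ to the data
$$\varphi(z)=(a,z),\qquad \gamma=e(u),\qquad Z=\varphi^{-1}(0),\qquad g=u.\tag{3.1}$$
The unit splits the counit, so $F(E)$ is the colimit of the cofibres of $\Sigma^\infty A\to\Sigma^\infty\mathrm{Fr}_n$. We fix $n\geq1$ and prove $(*)$ for this cofibre.

*Step 1: a polynomial model.* Define $\mathcal W(Y)$ in the same way as $\mathrm{Fr}_n(Y)$, but with $\varphi,\gamma$ polynomials and with $\varphi$ generating the ideal $I$ of $Z$ near $Z$. Both presheaves map to the presheaf $\mathcal N$ of triples $(Z,g,\bar\varphi)$, where $\bar\varphi$ is a list of $d+n$ generators of $I/I^2$.

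Fix a section $Y\to\mathcal N$ with $Y$ affine. It has a polynomial lift $(\varphi_0,\gamma_0)$. By Nakayama's lemma, every lift of $\bar\varphi$ generates $I$ near $Z$. So the homotopy $t(\varphi,\gamma)+(1-t)(\varphi_0,\gamma_0)$ contracts both $\mathcal W\times_{\mathcal N}Y$ and $\mathrm{Fr}_n\times_{\mathcal N}Y$ onto $Y$. Taking the colimit over all $Y\to\mathcal N$ shows that both maps to $\mathcal N$ are motivic equivalences. Hence so is $\mathcal W\to\mathrm{Fr}_n$.

*Step 2: representability.* Fix $D\ge1$. Let $V$ be the affine space of pairs $(\varphi,\gamma)$ of degree $\le D$, and let $W\subset\mathcal W$ be the corresponding subfunctor. Put
$$\widetilde Z=\{(\varphi,\gamma,z,u)\in V\times\mathbb A^n\times U:\ \varphi(z)=0,\ \gamma(z)=e(u)\}.$$
A lift of $Y\to V$ to $W$ is an open subscheme $Z\subset\widetilde Z_Y$, finite over $Y$, for which $Z\to\mathbb A^n_Y$ is a closed immersion.

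Let $\pi$ be the restriction of $\widetilde Z\to V$ to its quasi-finite locus. Open subschemes finite over the base are the sections of the constructible étale sheaf $\pi_!(\mathbb Z/2)$, whose formation commutes with base change. The closed immersion condition is open. Therefore $W$ is an algebraic space, étale and of finite type over $V$.

In particular $W$ is smooth and quasi-separated. It has a Nisnevich cover by a scheme, so homotopy purity holds for it by descent.

Let $W^0\subset W^1\subset W$ be the open subspaces where the fibres of $Z$ have length $0$ and length $\leq1$. Then $W^0\cong V$ is contractible, and (3.1) defines maps
$$A\longrightarrow W^1/W^0\longrightarrow W/W^0 .$$
Taking the colimit over $D$, we see that it suffices to prove $(*)$ for the two stable cofibres.

*Step 3: double points.* At a geometric point of $W\smallsetminus W^1$, the map $\varphi$ vanishes on a subscheme of $\mathbb A^n$ of length two. Such subschemes form a variety of dimension $2n$, and each imposes $2(d+n)$ independent linear conditions on $\varphi$. So $W\smallsetminus W^1$ has codimension at least $2d$.

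Stratify it by smooth schemes and apply purity. This shows that $\Sigma^\infty W/W^1$ is an iterated extension of Thom spectra of rank $\ge2d$. It therefore has property $(*)$.

*Step 4: simple points.* Over $W^1$, the universal $Z$ is a closed subspace $Z^1\subset W^1$ with complement $W^0$. It classifies sections of $\widetilde Z\to V$ that are open immersions. Thus $Z^1$ is the open subscheme of $\widetilde Z$ where the Jacobian $d\varphi(z)$ is injective.

Let $\mathrm{St}$ be the variety of injective $(d+n)\times n$ matrices. Taking Taylor coefficients at $z$ identifies $Z^1$ with the product of $U\times\mathrm{St}$ and an affine space. Its normal bundle is $\operatorname{coker}(d\varphi\colon\mathcal O^n\to\mathcal O^{d+n})$, whose Thom spectrum is that of the trivial bundle of rank $d$. Hence
$$\Sigma^\infty W^1/W^0\simeq T^d\wedge(U\times\mathrm{St})_+ .$$
The map (3.1) is transverse to $Z^1$, with preimage $0\times U$, and its Jacobian is constant. So the stable cofibre of $A\to W^1/W^0$ is $T^d\wedge U_+\wedge\mathrm{St}$, where $\mathrm{St}$ is pointed by that Jacobian.

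The complement of $\mathrm{St}$ in the affine space of matrices has codimension $d+1$. By purity, $\Sigma^\infty\mathrm{St}$ is $(d+1)$-effective. The cofibre is therefore $(2d+1)$-effective. This finishes the proof for infinite $k$.

*Step 5: finite fields.* Let $k$ be finite, and let $C$ be the cofibre of the $2d$-effective cover of $F(E)$. Both $F$ and effective covers commute with algebraic field extensions. So $C$ vanishes over the $\mathbb Z_\ell$-extension of $k$, for every prime $\ell$.

A map from a compact object to $C$ thus vanishes over an extension of $\ell$-power degree. By transfer, it is killed by an element of $\mathrm{End}(\mathbf 1)=\mathrm{GW}(k)$ [Mo] whose rank is a power of $\ell$. The rank zero ideal of $\mathrm{GW}(k)$ is nilpotent, so these elements for $\ell=3$ and $\ell=5$ generate the unit ideal. Hence $C=0$. ∎

## 4. The self-linking operation is stable over $\mathbb Z$

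Fix $m=2^r$ with $r\geq1$, and put
$$E=\Sigma^{2d,d}H\mathbb Z/m,\qquad E'=\Sigma^{4d+1,2d}H\mathbb Q_2/\mathbb Z_2 .$$
Let $\beta$ be the Bockstein of $\mathbb Z/m\to\mathbb Z/m^2\to\mathbb Z/m$. Let $\iota\colon\mathbb Z/m\to\mathbb Q_2/\mathbb Z_2$ send $1$ to $1/m$. The operation $u\mapsto\iota(u\cup\beta u)$ is a map $q\colon\Sigma^\infty\Omega^\infty E\to E'$. It is the composite of the diagonal $\Sigma^\infty\Omega^\infty E\to E\wedge E$ with a map $E\wedge E\to E'$.

**Theorem 4.1.** *In $\mathrm{SH}(\mathbb Z)$, the map $q$ factors through a map $\phi\colon E\to E'$.*

*Proof.* We must show that $q$ restricts to zero on $F(E)$.

*Step 1: reduction to $\mathbb Q$.* Over a perfect field, $H\mathbb Z$ is very effective [BHoy, 13.7]. By Lemma 2.1(b) and Theorem 3.1, every fibre $s^*F(E)$ is $2d$-effective. Over a finite-dimensional base, effectivity can be checked on fibres [BHoy, B.3]. So $F(E)$ is $2d$-effective.

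For any $2d$-effective spectrum over $\mathbb Z$, restriction to $\mathbb Q$ is an isomorphism on cohomology of weight $2d$. It suffices to check this on the generators $T^{2d}\wedge Y_+$, where it says that $\pi_0Y=\pi_0Y_{\mathbb Q}$. We therefore work over $\mathbb Q$ for the rest of the proof.

For $Y\in\mathcal C_d$, consider the mapping spectra
$$\Psi_\Lambda(Y)=\mathrm{map}(Y\wedge Y,\Sigma^{4d,2d}H\Lambda),\qquad\Phi_\Lambda(Y)=\mathrm{map}(F(Y),\Sigma^{4d,2d}H\Lambda).$$
Both functors take sifted colimits to limits. By property $(*)$, $\pi_i\Phi_\Lambda=0$ for $i>0$. The diagonal gives a natural map $\Delta\colon\Psi_\Lambda\to\Phi_\Lambda$. It suffices to show that $\Delta$ vanishes on $\pi_{-1}$ for $Y=E$ and $\Lambda=\mathbb Q_2/\mathbb Z_2$.

*Step 2: reduction to a Moore spectrum.* Let $E_0=T^d/m$, and let $J$ be the fibre of the unit map $E_0\to E$. We claim that $\Phi_\Lambda(E)\simeq\Phi_\Lambda(E_0)$.

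The fibre $I$ of $\mathbf 1\to H\mathbb Z$ is 1-effective [V2]. It is connective for the homotopy $t$-structure, because $K^{MW}_*\to K^M_*$ is onto [Mo]. So $\mathbb G_m^{-1}\wedge I$ is effective and connective, hence very effective [Ba, Proposition 4]. It follows that $J\in\mathcal C_d$ and $\Sigma J\in\mathcal C_{d+1}$.

For $Y\in\mathcal C_d$, the stable splitting of a product gives
$$F(Y\oplus J)\simeq F(Y)\oplus F(J)\oplus(\Sigma^\infty\Omega^\infty Y\wedge\Sigma^\infty\Omega^\infty J).$$
By Theorem 3.1, $\Sigma^\infty\Omega^\infty Y$ is $d$-effective and $\Sigma^\infty\Omega^\infty J$ is $(d+1)$-effective. Their product has no cohomology in weight $2d$. Thus
$$\Phi_\Lambda(Y\oplus J)\simeq\Phi_\Lambda(Y)\oplus\Phi_\Lambda(J).\tag{4.1}$$

Applying (4.1) to the bar construction $\Sigma J=|J^{\oplus\bullet}|$ gives $\Phi_\Lambda(\Sigma J)\simeq\Sigma^{-1}\Phi_\Lambda(J)$. The left side vanishes, since $F(\Sigma J)$ is $(2d+2)$-effective. So $\Phi_\Lambda(J)=0$. Applying (4.1) to $E=|E_0\oplus J^{\oplus\bullet}|$ now proves the claim. By naturality of $\Delta$, it suffices to treat $Y=E_0$.

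*Step 3: division by two.* Let $S$ be a finite sum of copies of the topological sphere spectrum. Put $L=\pi_0S$ and $Y=T^d\wedge S$. Then $\Psi_\Lambda(Y)$ is the discrete group $\mathrm{Hom}(L\otimes L,\Lambda)$. So $\Delta$ factors canonically through the connective cover of $\Phi_\Lambda(Y)$, which is $\pi_0\Phi_\Lambda(Y)$. The group $\pi_0\Phi_{\mathbb Z}(Y)$ has no 2-torsion, because $\pi_1\Phi_{\mathbb Z/2}(Y)=0$.

A basis of $L^\vee$ gives classes $x_i\in H^{2d,d}(\Omega^\infty Y;\mathbb Z)$, pulled back from $Y$. The map $\Delta$ sends a bilinear form $b=(b_{ij})$ to the restriction of $\sum b_{ij}x_ix_j$ to $F(Y)$. In particular $\Delta(b)=\Delta(b^t)$.

Modulo 2 we have $x_i^2=P^d(x_i)$, where $P^d$ is Voevodsky's stable operation over $\mathbb Q$ [V1, Lemma 9.8]. This class is pulled back from $Y$, so it vanishes on $F(Y)$. Hence $\Delta(b)$ is divisible by 2 for every symmetric integral form $b$, and the quotient is unique.

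The identity $\Delta(b)=\frac12\Delta(b+b^t)$ now factors $\Delta$ through the symmetric forms, naturally in $S$. Tensoring with $\Lambda$, we get a natural factorization
$$\Delta\colon\ \mathrm{Hom}(L\otimes L,\Lambda)\longrightarrow\mathrm{Hom}(\mathrm{Sym}^2L,\Lambda)\longrightarrow\pi_0\Phi_\Lambda(Y)\longrightarrow\Phi_\Lambda(Y).$$
The first three terms are discrete, so there are no higher coherences to check.

*Step 4: conclusion.* Use the bar construction to write the topological Moore spectrum modulo $m$ as $|S_\bullet|$, with each $S_j$ a finite sum of spheres. Then $L_\bullet=\pi_0S_\bullet$ is a free simplicial resolution of $\mathbb Z/m$.

Totalize the factorization of Step 3. Since $\mathbb Q_2/\mathbb Z_2$ is injective, the map on $\pi_{-1}$ for $Y=E_0$ factors through
$$\mathrm{Hom}(\pi_1\mathrm{Sym}^2L_\bullet,\ \mathbb Q_2/\mathbb Z_2).$$
The derived symmetric algebra of $\mathbb Z/m$ is $\mathbb Z[x]\otimes^L_{\mathbb Z[y]}\mathbb Z$, where $y\mapsto mx$. It is discrete because $mx$ is a nonzerodivisor. Thus $\pi_1\mathrm{Sym}^2L_\bullet=0$. ∎

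**Corollary 4.2.** *For every $u\in H_c^{2d}(X,\mathbb Z/m(d))$, one has $\phi^{\text{ét}}(u)=\iota(u\cup\beta u)$ in $H_c^{4d+1}(X,\mathbb Q_2/\mathbb Z_2(2d))$.*

*Proof.* Theorem 4.1 gives a pointed homotopy between two maps $\Omega^\infty E\to\Omega^\infty E'$. Kan extend it and sheafify. By Lemma 2.1(a) and (Q3), the result is a pointed homotopy between $\phi^{\text{ét}}$ and $u\mapsto\iota(u\cup\beta u)$, as maps of étale sheaves of spaces. Such maps agree on relative cohomology. ∎

## 5. Pushforward to projective space

Let $p$ be any prime. The first lemma replaces $X$ by a projective scheme carrying a cobordism class.

**Lemma 5.1.** *There exist $N\ge2d$, a closed immersion $i\colon Z\to P=\mathbb P^N_{\mathbb Z}$, a morphism $f\colon Z\to X$, and a class*
$$\theta\in\mathrm{MGL}_Z^{2c,c}(P),\qquad c=N+1-2d,$$
*with the following property. For some nonempty open $U\subset X[1/p]$, smooth over $\mathbb Z$, the map $f^{-1}(U)\to U$ is an isomorphism and $\theta$ restricts to the Thom class along $f^{-1}(U)$.*

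*Proof.* Choose a finite cover of $X$ by nonempty affine opens $U_a$, and finitely many generators $x_{ab}$ of each ring $\mathcal O(U_a)$. Using polar divisors, write $x_{ab}=s_{ab}/t_{ab}$. Here $s_{ab}$ and $t_{ab}$ are sections of a line bundle on $X$, and $t_{ab}$ is invertible on $U_a$.

Let $Z\subset X\times\prod_{a,b}\mathbb P^1$ be defined by the equations $s_{ab}w_{ab}=t_{ab}v_{ab}$, where $(v_{ab}:w_{ab})$ are the homogeneous coordinates. A geometric fibre of $Z\to\prod\mathbb P^1$ has at most one point over each $U_a$. So this proper map is finite, and $Z$ is projective. Over $\bigcap U_a$, the scheme $Z$ is the graph of a morphism and is cut out transversally.

We use Borel–Moore $\mathrm{MGL}$-homology over $\mathbb Z$ [DJK]. By the Jouanolou–Thomason trick [We, 4.4], there is a vector bundle torsor $\widetilde X\to X$ with $\widetilde X$ affine. Being affine and regular, $\widetilde X$ is smoothable and a local complete intersection over $\mathbb Z$. It therefore has a fundamental class, which descends to $X$ by homotopy invariance.

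Pull this class back to $X\times\prod\mathbb P^1$, and cap it with the localized first Chern classes of the equations of $Z$. The result is a class on $Z$ of relative dimension $2d-1$. By duality on the smooth scheme $P$, it is an element $\theta$ of the stated group. Take for $U$ any nonempty open subset of $\bigcap U_a$ that is smooth over $\mathbb Z[1/p]$. ∎

Regard $\theta$ as a map $i_*\mathbf 1_Z\to T^c\wedge\mathrm{MGL}$ in $\mathrm{SH}(P)$. For an $H\mathbb Z$-module $E$ over $\mathbb Z$, form the composite
$$i_*E_Z=i_*\mathbf 1_Z\wedge E\xrightarrow{\ \theta\wedge E\ }T^c\wedge\mathrm{MGL}\wedge E\xrightarrow{\ \rm act\ }T^c\wedge E .$$
Evaluate it on affine étale $P$-schemes $P'$ and precompose with $(\mathrm{Lan}\,E)(P'\times_PZ)\to E(P'\times_PZ)$ from (2.1). The source sheafifies to $i_*E_Z^{\text{ét}}$, as one checks on stalks. We obtain a map of sheaves of spectra
$$t\colon i_*E^{\text{ét}}_Z\to(T^c\wedge E)^{\text{ét}}_P .$$
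The next lemma is the usual Riemann–Roch argument for a stable operation. We do not need to know its coefficients.

**Lemma 5.2.** *Let $\phi\colon E\to E'$ be any map in $\mathrm{SH}(\mathbb Z)$ between $H\mathbb Z$-modules. There are finitely many integers $e_\alpha\ge0$, maps $t_\alpha\colon i_*E_Z^{\text{ét}}\to(T^{c+e_\alpha}\wedge E)_P^{\text{ét}}$, and maps $\phi_\alpha\colon T^{c+e_\alpha}\wedge E\to T^c\wedge E'$ in $\mathrm{SH}(\mathbb Z)$, such that*
$$t\circ\phi^{\text{ét}}=\sum_\alpha\phi_\alpha^{\text{ét}}\circ t_\alpha .$$

*Proof.* Since $H\mathbb Z$ is oriented, $\mathrm{MGL}\wedge H\mathbb Z=H\mathbb Z[b_1,b_2,\dots]$, with $b_n$ in bidegree $(2n,n)$. Hence
$$T^c\wedge\mathrm{MGL}\wedge E=\bigoplus_\alpha T^{c+e_\alpha}\wedge E .$$
Let $\theta_\alpha$ be the components of $\theta\wedge E$. They are induced by the components of $i_*\mathbf 1_Z\to T^c\wedge\mathrm{MGL}\wedge H\mathbb Z$. This map factors through a finite subsum, because $i_*\mathbf 1_Z=\Sigma^\infty P/(P\smallsetminus Z)$ is compact.

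Let $\phi_\alpha$ be the components of $\mathrm{act}\circ(T^c\wedge\mathrm{MGL}\wedge\phi)$. Then
$$\mathrm{act}\circ(\theta\wedge E')\circ i_*\phi=\mathrm{act}\circ(T^c\wedge\mathrm{MGL}\wedge\phi)\circ(\theta\wedge E)=\sum_\alpha\phi_\alpha\circ\theta_\alpha .$$
Construct $t_\alpha$ from $\theta_\alpha$ in the same way as $t$, and use the naturality of (2.1). ∎

**Proposition 5.3.** *For $\Lambda=\mathbb Z/p^r$ or $\mathbb Q_p/\mathbb Z_p$, both maps*
$$\widehat H_c^{4d+1}(X[1/p],\Lambda(2d))\longrightarrow H_c^{4d+1}(X,\Lambda(2d))\xrightarrow{\ tf^*\ }H_c^{2N+3}(P,\Lambda(N+1))$$
*are isomorphisms. The inverse of the first defines $\mathrm{tr}$.*

*Proof.* It suffices to take $\Lambda=\mathbb Z/m$. Let $Y$ be as in (Q4), of dimension $n$. Its fibre at $p$ has $p$-cohomological dimension at most $n$, and $\Lambda(n)$ lies in degrees $\le n$. So the restriction of $\Lambda(n)$ to that fibre has no cohomology in degree $2n+1$. Therefore
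$$\mathbb Z/m=\widehat H_c^{2n+1}(Y[1/p],\Lambda(n))\to H_c^{2n+1}(Y,\Lambda(n))\tag{5.1}$$
is onto. For $Y=P$, the projective bundle formula shows that the target has the direct summand $\widehat H^3_c(\mathbb Z,\Lambda(1))=\mathbb Z/m$. So (5.1) is bijective for $P$.

Choose a closed point $x\in U$. Along $U$, the map $t$ is multiplication by the Thom class. By étale purity, $tf^*$ maps $H_x^{4d+1}(X,\Lambda(2d))$ isomorphically to $H_x^{2N+3}(P,\Lambda(N+1))$. By (Q4) and the case of $P$, the composite in the statement is an isomorphism. Its first map is onto by (5.1), so both maps are isomorphisms. ∎

## 6. Stable operations on projective space

**Proposition 6.1.** *Let $m=2^r$ and $2k-1>N$. Every map $\psi\colon\Sigma^{2k,k}H\mathbb Z/m\to\Sigma^{2N+3,N+1}H\mathbb Q_2/\mathbb Z_2$ in $\mathrm{SH}(\mathbb Z)$ induces the zero map*
$$\psi^{\text{ét}}\colon H_c^{2k}(P,\mathbb Z/m(k))\to H_c^{2N+3}(P,\mathbb Q_2/\mathbb Z_2(N+1)).$$

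*Proof.* We find generators of the source and show that $\psi^{\text{ét}}$ kills each of them. With coefficients $\mathbb Z/m(k)$, there is an exact sequence
$$H^{2k-1}(P)\to H_G^{2k-1}(P(\mathbb R))\xrightarrow{\ \partial\ }H_c^{2k}(P)\to H^{2k}(P)\to H_G^{2k}(P(\mathbb R)).$$
Since $2k-1>N$, the equivariant groups agree with Tate cohomology. Put $h=c_1(\mathcal O(1))$. By the projective bundle formula, the first and last arrows are the sums, over $k-N\le n\le k$, of $h^{k-n}$ times the maps
$$H^a(\mathbb Z,\mathbb Z/m(n))\to\widehat H^a(G,\mathbb Z/m(n)),\qquad a=2n-1\ \text{ and }\ a=2n.\tag{6.1}$$
These maps behave as follows.

- For $n\ge2$, both are bijective. Indeed, $\mathbb Z/m(n)=Rj_*\mu_m^{\otimes n}$ on $\operatorname{Spec}\mathbb Z$ by (Q1), since $R^aj_*\mu_m^{\otimes n}=0$ for $a\ge2$. Tate's theorem for $\mathbb Z[1/2]$ in degrees $\geq3$ then applies [Mi, I.4.10(c), II.2.9].
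- For $a=2n$, the source is zero if $n<0$. It is also zero if $n=1$, because $\mathrm{Pic}(\mathbb Z)=\mathrm{Br}(\mathbb Z)=0$.
- For $a=n=0$, the map is the reduction $\mathbb Z/m\to\mathbb Z/2$.

Thus $H_c^{2k}(P)$ is generated by two kinds of classes:

1. any one lift of $2h^k$, if $k\le N$;
2. the classes $\partial w$, with $w\in\widehat H^{2n-1}(G,\mathbb Z/m(n))\,h^{k-n}$ and $n\le1$.

*Classes of the first kind.* Let $Q$ be the quadric $\sum x_i^2=0$ in a coordinate linear subspace of $P$ of codimension $k-1$. Its equations define a motivic class $\xi\in H_Q^{2k,k}(P;\mathbb Z/m)$ lifting $2h^k$. Since $Q(\mathbb R)=\emptyset$, cohomology with support in $Q$ maps naturally to $H_c(P)$. We take the image of $\xi$ as our lift. The class $\psi(\xi)$ lies in $H_Q^{2N+3,N+1}(P;\mathbb Q_2/\mathbb Z_2)$, which is zero by (Q3).

*Classes of the second kind.* Since $\psi^{\text{ét}}$ commutes with $\partial$, it suffices to prove that $\psi^{\text{ét}}(w)=0$. Let $\rho\colon\mathbf 1\to\mathbb G_m$ be the map given by $-1$. It commutes with all stable operations. Over $\mathbb R$ it acts as the nonzero class of $H^1(G,\mathbb Z(1))$, so it acts invertibly on $H^a_G(P(\mathbb R))$ for $a>N$.

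For large $M$, the coefficient of $h^{k-n}$ in $\rho^Mw$ has degree $2n-1+M>0$ and weight $n+M$. Since $n\leq1$, its degree is at most its weight. By (Q3), it comes from the motivic cohomology of $\mathbb R$. So $\rho^Mw$ is the image of a motivic class $\widetilde w$ on $P_{\mathbb R}$.

Now $\psi(\widetilde w)$ lies in the motivic group
$$H^{2N+2+M,\;N+1+M}(P_{\mathbb R};\mathbb Q_2/\mathbb Z_2).$$
This group vanishes, because the degree exceeds the weight plus the dimension. Hence $\rho^M\psi^{\text{ét}}(w)=0$, and so $\psi^{\text{ét}}(w)=0$. ∎

## 7. Proofs of the theorems

*Proof of Theorem A.* Write $x\in H_c^{2d}(X,\mathbb Q_p/\mathbb Z_p(d))$ as $\iota(u)$, where $u\in H_c^{2d}(X,\mathbb Z/m(d))$, $m=p^r$ and $\iota(1)=1/m$. Then
$$x\cup\delta\bar x=\iota(u\cup\beta u).$$
Twice this class is $\iota\beta(u^2)=0$, which settles the case of odd $p$.

Let $p=2$, and take $\phi$ from Theorem 4.1. Corollary 4.2 and Lemma 5.2 give
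$$tf^*\iota(u\cup\beta u)=t\,\phi^{\text{ét}}(f^*u)=\sum_\alpha\phi_\alpha^{\text{ét}}(t_\alpha f^*u).$$
The class $t_\alpha f^*u$ lies in $H_c^{2k}(P,\mathbb Z/m(k))$, where $k=c+d+e_\alpha\ge N+1-d$. As $N\ge2d$, we have $2k-1>N$. So every term vanishes by Proposition 6.1. The map $tf^*$ is injective by Proposition 5.3. Hence $\langle x,x\rangle=0$. ∎

*Proof of Theorem B.* Under either hypothesis, cup product is a perfect pairing of finite groups
$$\widehat H_c^a(X,\mathbb Z/m(d))\times H^{4d+1-a}(X,\mathbb Z/m(d))\to\mathbb Z/m,\qquad m=p^r.\tag{7.1}$$
In the semistable case this is [Sat, Theorem 1.2.2]. For $d=1$ it is the statement $\mathbf{AV}(X,1)$, proved in [FS, §3] using [Sai].

These sources take products in their own model $D$ of $\mathbb Z/m(2d)$, namely Sato's complex or Bloch's cycle complex. We check that this gives the same pairing. In both cases $D$ restricts to $\mu_m^{\otimes2d}$ on $X[1/p]$, and by purity it has no local cohomology along the fibre at $p$ in degrees $\le2d$. So a map to $D$ from a complex in degrees $\le2d$ is the same as a map to $Rj_*\mu_m^{\otimes2d}$ whose image on $\mathcal H^{2d}$ lies in $\mathcal H^{2d}(D)$.

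The sheaf $\mathcal H^{2d}(D)$ contains the symbols of units, since they are products. Hence (Q1) gives a map $\mathbb Z/m(2d)\to D$ compatible with products. It is the identity on $X[1/p]$, so it is compatible with traces by Proposition 5.3.

By (7.1), $H^{2d+1}(X,\mathbb Z_p(d))$ is a finitely generated $\mathbb Z_p$-module, Pontryagin dual to $\widehat H_c^{2d}(X,\mathbb Q_p/\mathbb Z_p(d))$. The map $H_c^{2d}\to\widehat H_c^{2d}$ is onto by (Q4). So the radical of the pairing on $S_p(X)$ is $S_p(X)\cap\ker\delta$.

The group $\ker\delta=H^{2d}(X,\mathbb Z_p(d))\otimes\mathbb Q_p/\mathbb Z_p$ is divisible and has finite index in $H^{2d}(X,\mathbb Q_p/\mathbb Z_p(d))$. It is contained in $S_p(X)$, because $H_G^{2d}(X(\mathbb R),-)$ is Tate cohomology and is killed by 2. Thus the radical is exactly the maximal divisible subgroup of $S_p(X)$.

So $\mathrm{Br}^d(X)_p$ is finite and the pairing on it is non-degenerate. It is alternating by Theorem A. ∎

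*The identification for surfaces.* Let $d=1$. The Kummer sequence gives
$$0\to\mathrm{Pic}(X)\otimes\mathbb Q_p/\mathbb Z_p\to H^2(X,\mathbb Q_p/\mathbb Z_p(1))\to\mathrm{Br}(X)[p^\infty]\to0 .$$
The space $X(\mathbb R)$ is a union of circles, and $H^1(G,\mu_{p^\infty})=0$. Hence
$$H^2_G(X(\mathbb R),\mu_{p^\infty})=\mathrm{Br}(\mathbb R)[p^\infty]^{\pi_0X(\mathbb R)}.$$
So $S_p(X)$ is an extension of $\mathrm{Br}_0(X)[p^\infty]$ by a divisible group. Therefore $\mathrm{Br}^1(X)_p$ is the non-divisible quotient of $\mathrm{Br}_0(X)[p^\infty]$, as claimed in §1.1.
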